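\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\s{\mathfrak{s}}
\def\g{\mathfrak{g}}
\def\m{\mathfrak{m}}
\def\CO{\mathcal{O}}
\def\sign{\operatorname{sign}}
\def\ind{\operatorname{ind}}
\def\pr{\operatorname{pr}}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}

\begin{document}

\title[Finite coverings of almost complex $4$-manifolds]{Finite coverings of almost complex $4$-manifolds with $c_1=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose all finite coverings of a closed, almost complex $4$-manifold with vanishing first Chern class have odd Seiberg-Witten invariant. Then the manifold has the integral homology of a $K3$-surface or of a torus bundle over the torus. It is homeomorphic to one of these if its fundamental group is residually finite. Both statements apply to every closed symplectic $4$-manifold with $c_1=0$.
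\end{abstract}
\maketitle

\section{Introduction}

Among compact K\"ahler surfaces, the integral first Chern class vanishes only for $K3$-surfaces, tori and bielliptic surfaces. In symplectic geometry, all orientable $T^2$-bundles over $T^2$ join the list \cite{Geiges}. It is conjectured that the list is then complete up to diffeomorphism, compare \cite{Donaldson}, \cite{Li1}.

The main evidence is a theorem of Bauer \cite{Bauer}, see also Li \cite{Li2}: A closed, almost complex $4$-manifold with $c_1=0$ and $b_2^+\geq4$ has even Seiberg-Witten invariant. It follows that a symplectic example has the Betti numbers of a manifold on the list. We show that the parity of the invariant also controls torsion, and for residually finite fundamental groups even the homeomorphism type, once finite coverings are taken into account.

Manifolds and their finite coverings are assumed connected. The Seiberg-Witten invariant is that of the canonical $spin^c$-structure. For $c_1=0$ and $b_2^+=1$, its parity does not depend on the chamber \cite{Baraglia}. Let $t(X)$ be the minimal number of generators of the torsion subgroup of $H_1(X;\Z)$.

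\begin{theorem}\label{main}
Let $X$ be a closed, almost complex $4$-manifold with $c_1(X)=0$ and $b_2^+(X)\geq1$. Each of the following conditions implies that some finite covering of $X$ has even Seiberg-Witten invariant:
\begin{enumerate}
\item $b_2^+(X)+t(X)\geq4$.
\item The group $\pi_1(X)$ is residually finite, and $X$ is homeomorphic neither to a $K3$-surface nor to a $T^2$-bundle over $T^2$.
\item $b_1(X)\geq3$, and the integral cohomology ring of $X$ is not that of a principal circle bundle over $T^3$.
\end{enumerate}
\end{theorem}

Finite coverings of a symplectic manifold are symplectic. By Taubes \cite{Taubes}, their Seiberg-Witten invariants are $\pm1$, in the symplectic chamber if $b_2^+=1$. So none of the three conditions can hold in the symplectic case.

\begin{corollary}\label{homology}
A closed symplectic $4$-manifold $X$ with $c_1(X)=0$ has the integral homology of a $K3$-surface or of a $T^2$-bundle over $T^2$. In particular, $b_1(\tilde X;\F_p)\leq4$ for all finite coverings $\tilde X$ and all primes $p$.
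\end{corollary}

Indeed, as recalled at the beginning of the next section, there are two cases. Either $b_2^+=3$, $b_2^-=19$ and $b_1=0$, and then $t(X)=0$. Or the Euler characteristic vanishes and $b_1=1+b_2^+$. Then $H_1(X;\Z)$ is the sum of $\Z^2$ and a group with two generators, and it determines the other homology groups. All such sums occur: For $a,c\geq0$, the product of a circle with the mapping torus of
$$\begin{pmatrix}1&-ac\\ a&1-a^2c\end{pmatrix}\in SL_2(\Z)$$
is a symplectic $T^2$-bundle over $T^2$ with $c_1=0$ and $H_1=\Z^2\oplus\Z/a\oplus\Z/ac$.

If $c_1$ is torsion and nonzero, a symplectic $4$-manifold is an integral homology Enriques surface (\cite{Li1}, prop.~6.3). So the integral homology of minimal symplectic $4$-manifolds of Kodaira dimension zero is now completely determined.

\begin{corollary}\label{homeo}
A closed symplectic $4$-manifold with $c_1=0$ and residually finite fundamental group is homeomorphic to a $K3$-surface or to a $T^2$-bundle over $T^2$.
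\end{corollary}

\begin{remark}
The examples above and the $K3$-surface show that the bound in \ref{main}(1) is sharp for each value of $b_2^+\leq3$. Coverings cannot be avoided in (1), and residual finiteness cannot be omitted in (2).
\end{remark}

Indeed, let $\Sigma$ be a smooth spin rational homology $4$-sphere. Then $K3\#\Sigma$ is almost complex with $c_1=0$, and its Seiberg-Witten invariant is odd (\cite{MorganSzabo}; \cite{Baraglia}, thm~1.1). If $\Sigma$ is a spun lens space with fundamental group $\Z/3$, then $b_2^++t=4$. Higman's infinite group without nontrivial finite quotients \cite{Higman} has a balanced presentation, so it is the fundamental group of a homology $4$-sphere $\Sigma$. For this choice $K3\#\Sigma$ has no proper finite covering and is not simply connected.

The conjecture itself remains open. We prove nothing about diffeomorphism types, and we cannot answer the following question, which for homology $K3$-surfaces is due to Bauer \cite{Bauer}.

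\begin{question}
Is the fundamental group of a closed symplectic $4$-manifold with $c_1=0$ always residually finite?
\end{question}

The proof below does show that this group has a subgroup of finite index whose finite quotients are all metabelian.

The first parity results are due to Morgan and Szab\'o \cite{MorganSzabo} for $b_1=0$ and to Ruberman and Strle \cite{RS} for homology tori. After the work of Bauer and Li, Baraglia \cite{Baraglia} computed the mod $2$ invariants of all spin structures. The bound $b_1(\tilde X;\F_p)\leq4$ in \ref{homology} was conjectured by Friedl and Vidussi (\cite{FV2}, section~2), who proved it for manifolds with a free circle action \cite{FV1}. They also showed that a symplectic example with $b_1>0$, residually finite fundamental group $\pi$ and $H^2(\pi;\Z\pi)=0$ is aspherical, and that it is determined up to homeomorphism by $\pi$ if $\pi$ is an infrasolvmanifold group. Which groups occur was left open, even for $\pi=\Z^2$. The case $b_1=0$ of our results is contained in \cite{MorganSzabo} and \cite{Bauer}.

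Gauge theory enters the proof only through the theorems of Bauer and Baraglia. These quickly give the bound for $p=2$. By an argument taken from Lubotzky and Mann \cite{LM}, a subgroup of finite index then has only solvable finite quotients. The main work is to pass from this to odd primes. If the homology of a free abelian covering were too large, the vanishing of the Euler characteristic would let us construct a nonsolvable linear representation of the fundamental group of an infinite cyclic covering. Hrushovski's theorem on correspondences turns such a representation into a nonsolvable finite quotient. The use of that theorem to produce finite quotients goes back to Borisov and Sapir \cite{BS}.

\section{Proof of the main theorem}

Call a closed, almost complex $4$-manifold $X$ with $c_1=0$ and $b_2^+\geq1$ \emph{odd} if all its finite coverings, $X$ included, have odd Seiberg-Witten invariant. We have to show that an odd manifold satisfies none of the conditions in \ref{main}. Finite coverings of odd manifolds are odd.

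Let $X$ be odd. Its canonical $spin^c$-structure comes from a spin structure $\s$. The relation $c_1^2=2\chi+3\sign$ reads
$$4(1-b_1+b_2^+)+\sign(X)=0,$$
and $b_2^+\leq3$ by Bauer's theorem. Together with Rochlin's theorem this leaves two cases, as in \cite{Bauer}. If the signature is $-16$, then $b_2^+=3$ and $b_1=0$, and there is no proper finite covering, because the signature is multiplicative. Otherwise $\sign(X)=\chi(X)=0$ and $b_1=1+b_2^+\in\{2,3,4\}$.

In the second case we use three results of Baraglia (\cite{Baraglia}, thms~1.1, 1.6 and 1.4). They hold for any closed smooth spin $4$-manifold $X$ of signature zero with $b=b_1=1+b_2^+\in\{2,3,4\}$. A basis of $H^1(X;\Z)$ defines a map $X\to T^b$. A regular fiber $F$ is normally framed, so a spin structure $\s$ on $X$ induces one on $F$. Let $\ind(F,\s)$ be the mod $2$ index of the Dirac operator of $F$. For $b=4$ this is the number of points of $F$ modulo $2$.
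\begin{itemize}
\item[(B1)] $SW(X,\s)\equiv\ind(F,\s)\bmod2$.
\item[(B2)] The function $A\mapsto SW(X,\s+A)\bmod2$ on $H^1(X;\F_2)$ is a polynomial of degree at most $4-b$.
\item[(B3)] If $b\leq3$ and $X'$ is a smooth manifold homeomorphic to $X$, there is a bijection between the spin structures of $X$ and $X'$ which preserves the parity of $SW$.
\end{itemize}

\begin{notation}
\begin{enumerate}
\item A group will be called {\rm prosolvable} if all its finite quotients are solvable. This property passes to subgroups of finite index. A group is {\rm virtually prosolvable} if it has a prosolvable subgroup of finite index.
\item The derived series of a group $G$ is denoted by $G=G^{(0)}\supset G^{(1)}\supset\cdots$.
\item A {\rm $\Z^r$-covering} is a connected regular covering with deck group $\Z^r$. We write $b_1(Y)$ and $b_1(Y;\F_p)$ for the dimensions of $H_1(Y;\Q)$ and $H_1(Y;\F_p)$.
\end{enumerate}
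\end{notation}

\begin{lemma}\label{two}
The fundamental group of an odd manifold $X$ of signature zero is virtually prosolvable and is not isomorphic to $\Z^2$.
\end{lemma}

\begin{proof}
Choose a finite covering $X_0$ whose first Betti number $b\leq4$ is maximal. We claim that $b_1(X';\F_2)\leq4$ for every finite covering $X'$ of $X_0$.

Let $U\subset H^1(X';\F_2)$ be a complement to the image of $H^1(X';\Z)$. For $0\neq A\in U$, consider the associated double covering $X_A$. Since $A$ does not lift to an integral class, $\pi_1(X_A)$ maps onto $H_1(X';\Z)/\mathrm{torsion}$. Since also $b_1(X_A)=b$, a basis of $H^1(X';\Z)$ pulls back to a basis of $H^1(X_A;\Z)$. So the fiber $F_A$ of $X_A\to T^b$ is the double covering, possibly trivial, defined by $A$ on the fiber $F$ of $X'\to T^b$. Splitting harmonic spinors under the deck transformation gives
$$\ind(F_A,\s)=\ind(F,\s)+\ind(F,\s+A).$$
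Both $X'$ and $X_A$ are odd. By (B1), the function $SW(X',\s+A)\bmod2$ on $U$ is therefore the characteristic function of the origin. As a polynomial it has degree $\dim U$. Now (B2) gives $\dim U\leq4-b$, which is the claim.

Put $\Gamma=\pi_1(X_0)$. By the claim, every $2$-subgroup of a finite quotient of $\Gamma$ is generated by four elements. Choose a finite quotient $\Gamma/\Delta$ whose Sylow $2$-subgroup needs the largest number of generators. Let $L\subset\Delta$ be normal of finite index in $\Gamma$, and let $P$ be a Sylow $2$-subgroup of $\Gamma/L$. By maximality, $P\cap(\Delta/L)$ lies in the Frattini subgroup of $P$. By a theorem of Tate (\cite{Huppert}, IV.4.7), this implies that $\Delta/L$ has a normal subgroup of odd order and $2$-power index. So $\Delta/L$ is solvable by the Feit--Thompson theorem \cite{FT}. Hence $\Delta$ is prosolvable.

A closed spin $4$-manifold with $\chi=0$ and fundamental group $\Z^2$ is homeomorphic to $S^2\times T^2$ (\cite{Hillman}, cor.~6.11.1). There the fiber $F$ is a sphere. By (B1) and (B3), such a manifold is not odd.
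\end{proof}

The remaining lemmas do not use gauge theory. We need the following theorem of Hrushovski (\cite{Hrushovski}; a geometric proof is in \cite{Varshavsky}, thm~0.1). Let $e_1,e_2:D\to B$ be dominant morphisms of irreducible schemes of finite type over $\overline\F_\ell$, with $B$ defined over a finite field. Then there are a point $y\in D(\overline\F_\ell)$ and a power $Fr$ of the Frobenius of $B$ with $e_2(y)=Fr(e_1(y))$. Consequences similar to the next lemma appear in \cite{OPS}, section~7.

\begin{lemma}\label{path}
Let $A$ be a separated scheme of finite type over $\Z$ and $C\subset A\times A$ a closed subscheme. A {\rm path} over a field $k$ is a sequence $(y_j)_{j\in\Z}$ in $A(k)$ with $(y_j,y_{j+1})\in C(k)$ for all $j$. If there is a path over some field, then there is a periodic path over a finite field.
\end{lemma}

\begin{proof}
A \emph{chain} is a sequence of scheme-theoretic points $c_j\in C$ with $\pr_2(c_j)=\pr_1(c_{j+1})$. In the constructible topology, $A$ and $C$ are compact Hausdorff and the projections are continuous. So the chains indexed by $\Z$ form a compact space, which is nonempty by assumption. Let $\Omega$ be a minimal nonempty closed subset invariant under the shift.

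Among the points $\pr_1(c_0)$ with $c\in\Omega$, choose one, $\xi$, whose Zariski closure $B$ is minimal. On $\Omega$ the conditions $\pr_1(c_0)=\xi$ and $\pr_1(c_0)\in B$ are equivalent, so they define a nonempty open subset. Every forward orbit in $\Omega$ is dense. Hence some finite chain of length $m\geq1$ begins and ends at $\xi$. It is the image of a point of the $m$-fold fiber product of $C$ over $A$. Let $D$ be the closure of that point. Initial and terminal points define dominant morphisms $e_1,e_2:D\to B$ of integral schemes. After replacing $D$ by a dense open subset, both are flat.

The image $e_1(D)$ is open and dense in $B$. So we can choose a prime $\ell$ such that, for $\F=\overline\F_\ell$, the scheme $B_\F$ is nonempty and $e_1(D_\F)$ is dense in it. Each generic point of $B_\F$ is then the image under $e_1$ of a generic point of $D_\F$. By flatness, $e_2$ maps the latter to a generic point of $B_\F$. There are finitely many of these, so some finite chain of points of $D_\F$ begins and ends at the generic point of a component $B'$ of $B_\F$. As before we obtain an irreducible $\F$-variety $D'$ of finite paths, of some length $m'\geq1$, for which both end point maps $D'\to B'$ are dominant.

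By Hrushovski's theorem there is a finite path $y_0,\dots,y_{m'}$ over $\F$ with $y_{m'}=Fr(y_0)$. Since $A$ and $C$ are defined over $\Z$, the rule $y_{j+m'}=Fr(y_j)$ extends it to a path. This path lies over a finite field and is periodic.
\end{proof}

\begin{lemma}\label{linear}
Let $\pi$ be a finitely presented prosolvable group. Let $N\subset K$ be normal subgroups of $\pi$ with $\pi/K\cong\Z$. Suppose $\rho:K\to GL_n(k)$ is a representation over a field such that $N\cap\ker\rho$ is normal in $\pi$. Then $\rho(N)$ is solvable.
\end{lemma}

\begin{proof}
By Zassenhaus' theorem (\cite{Wehrfritz}, ch.~3) there is a number $s=s(n)$ such that every solvable subgroup of $GL_n$ over any field has derived length at most $s$. If $\rho(N)$ is not solvable, choose $g\in N^{(s)}$ with $\rho(g)\neq1$. Let $t\in\pi$ generate $\pi/K$. By assumption, $\rho(t^jgt^{-j})\neq1$ for all $j$.

The group $\pi$ has a finite presentation whose generators are $t$ and a tuple $x=(x_1,\dots,x_r)$ in $K$. After enlarging the tuple, we may assume that $x_1=g$ and that all relators are words $R(x,txt^{-1})$. Then $K$ is presented by the tuples $x^{j}=t^jxt^{-j}$, $j\in\Z$, and the relators $R(x^{j},x^{j+1})$. Let $A\subset GL_n^r$ be the open subscheme on which the first matrix differs from $1$. Let $C\subset A\times A$ be defined by the relators $R$. The sequence $\rho(x^{j})$ is a path.

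By \ref{path} there is a homomorphism $\sigma$ from $K$ to $GL_n$ of a finite field which is invariant under conjugation by some $t^m$, $m\geq1$, and satisfies $\sigma(g)\neq1$. As $g\in K^{(s)}$, its image is not solvable. Setting $\sigma(t^m)=1$ extends $\sigma$ to a subgroup of finite index in $\pi$. This is a contradiction.
\end{proof}

The first application uses the description of Massey products by triangular matrices, compare \cite{Dwyer}. We also need Howie's criterion (\cite{Howie}; see \cite{Button}, thm~2.1 and the note following it): If a finitely presented group maps onto $\Z$ with kernel $K$, and $H_1(K;\F_p)$ is infinite dimensional, then a subgroup of finite index maps onto a nonabelian free group. Such a group is not prosolvable.

\begin{lemma}\label{finite}
Let $X$ be a closed oriented $4$-manifold with $\chi(X)=0$ and prosolvable fundamental group $\pi$. Let $\hat X$ be the covering with deck group $H=H_1(X;\Z)/\mathrm{torsion}$. Then $H_*(\hat X;\F_p)$ is finite dimensional for every prime $p$.
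\end{lemma}

\begin{proof}
We may assume $H\neq0$. Fix an uncountable algebraically closed field $k$ of characteristic $p$. Consider the torus $T=\Hom(H,k^*)$, and let $k_v$ be the local system with monodromy $v\in T$. The set
$$V=\{v\in T\mid H^1(X;k_v)\neq0\}$$
is Zariski closed, is defined over $\F_p$ and contains $1$. For $v\neq1$ the cohomology of $k_v$ vanishes in degrees $0$ and $4$, and $H^3(X;k_v)$ is dual to $H^1(X;k_{v^{-1}})$. Because $\chi(X)=0$, all cohomology of $k_v$ vanishes if $v$ lies outside $W=V\cup V^{-1}$. The finitely generated $k[H]$-module $H_*(\hat X;k)$ is thus supported in $W$. It suffices to show that $W$ is finite.

\smallskip\emph{Step 1: $W$ contains no coset of a subtorus of positive dimension.}
Otherwise $V$ contains a coset $\{\tau z^\varphi\mid z\in k^*\}$ for an epimorphism $\varphi:\pi\to\Z$. The possible $\tau$ form a closed set defined over $\overline\F_p$. So we may take $\tau$ of finite order, necessarily prime to $p$. Restriction to $\pi'=\ker\tau$ is injective in cohomology. Hence $H^1(\pi';k_{z^\varphi})\neq0$ for all $z$, which forces $H_1(\pi'\cap\ker\varphi;\F_p)$ to be infinite dimensional. This contradicts Howie's criterion.

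\smallskip\emph{Step 2: Choice of characters.}
Suppose $d=\dim W>0$. We will find an integer $n$ divisible by $3$, an epimorphism $\varphi:\pi\to\Z$ and an $n$-periodic sequence $(v_i)_{i\in\Z}$ in $V$ such that
\begin{itemize}
\item[(a)] $v_1,\dots,v_n$ are distinct and different from $1$;
\item[(b)] the product $q=v_1\cdots v_n$ is trivial on $K=\ker\varphi$;
\item[(c)] $v_iv_{i+1}\cdots v_{j-1}\notin W$ whenever $j-i\geq2$.
\end{itemize}

Let $S$ be an irreducible component of $V$ of dimension $d$. Let $S_m$ be the closure of the set of products of $m$ elements of $S$. If $\dim S_2=d$, then $vS=S_2$ for all $v\in S$, and $S$ is a coset of its stabilizer. So Step~1 gives $\dim S_2>d$. As $S$ is defined over $\overline\F_p$, it contains a point $\tau$ of finite order. The irreducible closed sets $\tau^{-m}S_m$ increase with $m$. From some $m_0$ on they are equal to a closed submonoid $T_0$ of $T$, which is a subtorus. Fix $n\geq2m_0$ divisible by $3$ and by the order of $\tau$.

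The product map $\mu:S^n\to T_0$ is dominant. For a nonempty proper subset $I\subset\Z/n$, let $\mu_I$ be the product of the coordinates in $I$, and put
$$d_I=\dim S_{\min(|I|,\,n-|I|)}.$$
One of $I$ and its complement has at least $m_0$ elements. So the image of $(\mu,\mu_I)$ has dimension $\dim T_0+d_I$. Choose a dense open set $U\subset S^n$ on which (a) holds, on which the fibers of $\mu$ have pure dimension $nd-\dim T_0$, and on which the fibers of each $(\mu,\mu_I)$ have pure dimension $nd-\dim T_0-d_I$.

The one-dimensional subtori have dense union in $T_0$. So there is an epimorphism $\varphi$ such that $z^\varphi\in\mu(U)$ for all but finitely many $z\in k^*$. By Step~1, only finitely many $z$ satisfy one of the conditions
$$z^\varphi\in W,\qquad z^\varphi S\subset W,\qquad z^\varphi S^{-1}\subset W.$$
Choose $z$ with $q=z^\varphi\in\mu(U)$ such that no positive power of $z$ satisfies any of them. Let $Z$ be an irreducible component of $U\cap\mu^{-1}(q)$. By the choice of $U$, the image $\mu_I(Z)$ has dimension at least $d_I$. In particular each coordinate maps $Z$ densely to $S$.

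Write $j-i=mn+c\geq2$ with $0\leq c<n$. The product in (c) is a function on $Z$ of the form $q^m\mu_I$ with $|I|=c$, where $\mu_\emptyset=1$. Its image is not contained in $W$:
\begin{itemize}
\item for $c=0$ it is $q^m$ with $m\geq1$;
\item for $c=1$ it is dense in $q^mS$ with $m\geq1$;
\item for $c=n-1$ it is dense in $q^{m+1}S^{-1}$;
\item for $2\leq c\leq n-2$ it has dimension at least $d_I>d$.
\end{itemize}
Since $k$ is uncountable, some point of $Z$ satisfies all conditions (c).

\smallskip\emph{Step 3: A representation.}
Define characters $w_i$, $i\in\Z$, by $w_0=1$ and $w_i/w_{i+1}=v_i$. We construct functions $a_{ij}:\pi\to k$ for all integers $i\leq j$ with
$$a_{ii}=w_i,\qquad a_{ij}(\gamma\gamma')=\sum_{i\leq l\leq j}a_{il}(\gamma)a_{lj}(\gamma'),\qquad a_{i+n,j+n}=q^{-1}a_{ij}.$$
Use induction on $j-i$. It suffices to solve the second equation for $0\leq i<n$. The third then defines the remaining functions, and they satisfy the second because $q$ is a character. For $j=i+1$ the equation says that $a_{ij}/w_j$ is a cocycle with values in $k_{v_i}$. We choose one with nonzero class. For $j-i\geq2$ it says that the $2$-cocycle
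$$(\gamma,\gamma')\mapsto w_j(\gamma\gamma')^{-1}\sum_{i<l<j}a_{il}(\gamma)a_{lj}(\gamma')$$
with values in $k_{w_i/w_j}$ is the coboundary of $-a_{ij}/w_j$. This can be solved, since $H^2(\pi;k_{w_i/w_j})$ injects into $H^2(X;k_{w_i/w_j})$, which vanishes by (c).

So $a=(a_{ij})$ is a homomorphism from $\pi$ to the group of invertible upper triangular $\Z\times\Z$-matrices. By (b), the matrices in $a(K)$ are $n$-periodic. The ring of such periodic matrices embeds into $M_n(k[[u]])$ by
$$(a_{ij})\mapsto\Big(\sum_{m\geq0}a_{i,j+mn}u^m\Big)_{0\leq i,j<n}.$$
We obtain a representation $\rho:K\to GL_n(k((u)))$ whose kernel $K\cap\ker a$ is normal in $\pi$.

Let $N=\pi_1(\hat X)\subset K$. The matrices in $a(N)$ are unipotent. So for $\gamma\in N^{(s)}$ we have $a_{ij}(\gamma)=0$ if $0<j-i<2^s$. We claim that the leading vectors $(a_{i,i+2^s}(\gamma))_{i\in\Z/n}$, $\gamma\in N^{(s)}$, span $k^n$ for every $s$.

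On $N$ the functions $a_{i,i+1}$ are homomorphisms. They are nonzero, as $H^1(H;k_{v_i})=0$ for $v_i\neq1$. Under conjugation by $\pi$ they are eigenvectors for the distinct characters $v_i$. So they are linearly independent, which settles $s=0$. Now put $h=2^s$. The commutator of two elements of $N^{(s)}$ with leading vectors $x$ and $y$ has leading vector $(x_iy_{i+h}-y_ix_{i+h})_i$. This expression is bilinear. On the standard basis vectors with indices $l$ and $l+h$ it yields the one with index $l$, because $n$ does not divide $2h$. The claim follows by induction.

Thus $\rho(N)$ is not solvable, contrary to \ref{linear}.
\end{proof}

Finite dimensionality brings into play the duality of Milnor \cite{Milnor} and Barge \cite{Barge}. We include the proof of the part we need.

\begin{lemma}\label{duality}
Let $X$ be a closed oriented $4$-manifold with $\chi(X)=0$ and virtually prosolvable fundamental group. Let $Y\to X$ be a $\Z^r$-covering, $r\in\{2,3\}$.
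\begin{enumerate}
\item $H_i(Y;\Z)=0$ for $i>4-r$, and $H_{4-r}(Y;\Z)\cong\Z$ with trivial action of the deck group.
\item $H_1(Y;\Z)$ is torsion free of finite rank. For all primes $p$ we have $b_1(Y;\F_p)\leq b_1(Y)$, with equality for almost all $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'$ be a finite regular covering of $X$ with prosolvable group. The covering $\hat X'$ from \ref{finite} is a regular covering of $Y$ whose deck group is finitely generated and virtually abelian. By the Cartan--Leray spectral sequence, $H_*(Y;\F_p)$ is finite dimensional for all $p$. Each $H_i(Y;\Z)$ is a finitely generated $\Z[\Z^r]$-module. By generic freeness it becomes free over $\Z[1/c]$ after inverting a suitable integer $c$. Its rank is thus the dimension of its reduction modulo any $p\nmid c$, and is finite.

Let $k$ be $\Q$ or $\F_p$ and put $\Lambda=k[\Z^r]$. For a finite dimensional $\Lambda$-module $M$, the group $\Ext^i_\Lambda(M,\Lambda)$ vanishes unless $i=r$. Poincar\'e duality on $X$ and the universal coefficient spectral sequence therefore give
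$$H_{4-j}(Y;k)\cong H^j(X;\Lambda)\cong\Ext^r_\Lambda(H_{j-r}(Y;k),\Lambda),$$
up to the standard involution of $\Lambda$. So $H_i(Y;k)=0$ for $i>4-r$, and $H_{4-r}(Y;k)$ is the trivial module $k$.

The $p$-torsion of $H_i(Y;\Z)$ is a quotient of $H_{i+1}(Y;\F_p)$. Hence $H_i(Y;\Z)$ is torsion free for $i\geq4-r$, and zero for $i>4-r$. The group $H_{4-r}(Y;\Z)$ is a nonzero finitely generated submodule of the trivial module $\Q$, so it is $\Z$. Its reduction modulo $p$ is then all of $H_{4-r}(Y;\F_p)$. So $H_{3-r}(Y;\Z)$ is torsion free as well. Finally, the reduction modulo $p$ of a torsion free group has dimension at most the rank.
\end{proof}

Now let $r=2$ and write $\pi=\pi_1(X)$, $N=\pi_1(Y)$. Call a finite covering of $Y$, and also its fundamental group, \emph{admissible} if this group is $N\cap\pi'$ for a subgroup $\pi'$ of finite index in $\pi$. An admissible covering is a $\Z^2$-covering of a finite covering of $X$, so \ref{duality} applies to it.

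Suppose $N_1\subset N$ has finite index and is normal in $\pi$. Then $\pi/N_1$ is finitely generated with finite commutator subgroup. So it has a central subgroup $\Z^2$ of finite index, and every group between $N_1$ and $N$ is admissible. Taking for $N_1$ the kernel of $N\to H_1(Y;\F_\ell)$, we see that every regular covering $Y'\to Y$ with an elementary abelian $\ell$-group $E$ as deck group is admissible. The module $\F_\ell[E]$ has a filtration with trivial quotients. Comparing Euler characteristics over $\F_\ell$ gives
\begin{equation}\label{euler}
2-b_1(Y';\F_\ell)=|E|\,\big(2-b_1(Y;\F_\ell)\big).
\end{equation}

The second application of \ref{linear} looks for periodic points in a deformation space. This idea is borrowed from de Jong \cite{deJong}. The comparison of multiplicities in Step~3 is that of Shub and Sullivan \cite{SS}.

\begin{lemma}\label{rank}
In the situation of \ref{duality} with $r=2$, the Betti number $b_1(Y)$ is $0$ or $2$.
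\end{lemma}

\begin{proof}
Suppose $b_1(Y)=1$. For a large prime $\ell$ there is a regular covering with $|E|=\ell$. The right hand side of \eqref{euler} is then $\ell>2$, which is impossible.

Suppose $b_1(Y)\geq3$. First Betti numbers do not decrease under finite coverings, so we may assume that $\pi$ is prosolvable. Note that, by \eqref{euler} and \ref{duality}(2), we have $b_1(Y')>b_1(Y)$ whenever $E\neq0$ and $b_1(Y;\F_\ell)=b_1(Y)$.

\smallskip\emph{Step 1: A finite quotient of $N$.}
Choose an odd prime $\nu$ with $b_1(Y;\F_\nu)=b_1(Y)$ and a regular covering $Y_1\to Y$ with group $C=\langle c\rangle$ of order $\nu$. Then $b_1(Y_1)>b_1(Y)$. By Dirichlet's theorem there is an odd prime $\ell\equiv-1\bmod\nu$ with $b_1(Y_1;\F_\ell)=b_1(Y_1)$. The coinvariants of $C$ on $H_1(Y_1;\F_\ell)$ are $H_1(Y;\F_\ell)$, which is smaller. So $H_1(Y_1;\F_\ell)$ has a nontrivial irreducible quotient $E$. By the choice of $\ell$, we have $E\cong\F_\ell^2$, and $c$ acts with determinant $1$ and without eigenvectors.

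The corresponding covering $Y_2\to Y_1$ is admissible, and it is regular over $Y$ with group $G=E\rtimes C$. Again $b_1(Y_2)>b_1(Y_1)$. Choose an odd prime $p\neq\ell,\nu$ with $b_1(Y_2;\F_p)=b_1(Y_2)$. Then $b_1(Y_2;\F_p)>b_1(Y_1;\F_p)$, so $E$ acts nontrivially on $H^1(Y_2;\F_p)$.

Let $\kappa$ be a sufficiently large finite field of characteristic $p$, with ring of Witt vectors $\CO$. Since $C\subset SL(E)$, the Schr\"odinger representation of the Heisenberg group of order $\ell^3$ extends to the semidirect product with $C$. This gives a homomorphism $G\to PGL_\ell(\CO)$. The elements $a\in E$ are represented by matrices $U_a$, which reduce to a basis of $M_\ell(\kappa)$. The product $U_aU_b$ is a unit multiple of $U_{a+b}$, and $U_aU_b=\zeta^{\det(a,b)}U_bU_a$ for a primitive $\ell$-th root of unity $\zeta$.

The adjoint module $\g=M_\ell(\kappa)/\kappa$ is the sum of the lines $\kappa U_a$ with $a\neq0$. The group $E$ acts on these lines by its distinct nontrivial characters, and $C$ permutes them freely. Therefore:
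\begin{itemize}
\item[(i)] $\g$ is the sum of all irreducible $\kappa G$-modules on which $E$ acts nontrivially.
\item[(ii)] Over any extension field of $\kappa$, a nonzero $G$-invariant subspace of $\g$ contains two elements with nonzero bracket.
\end{itemize}
For (ii), observe that such a subspace contains some $U_a$ and $U_{ca}$, and that $a$ and $ca$ are linearly independent.

\smallskip\emph{Step 2: Deformations.}
Let $\rho_0:N\to G\to PGL_\ell(\CO)$ be the composition and put $N_0=\pi_1(Y_2)$. As $p\nmid|G|$, we have $H^i(Y;\g)=(H^i(Y_2;\kappa)\otimes\g)^G$. By \ref{duality}, both $H^2(Y_2;\kappa)$ and its invariant part $H^2(Y;\kappa)$ have dimension $1$. So $G$ acts trivially on it. Using (i) and the inclusion $H^2(N;\g)\subset H^2(Y;\g)$, we get
$$H^0(N;\g)=0,\qquad H^2(N;\g)=0,\qquad 0<m=\dim H^1(N;\g)<\infty.$$

Consider lifts $N\to PGL_\ell(B)$ of $\rho_0\bmod p$, where $B$ is a complete noetherian local $\CO$-algebra with residue field $\kappa$. Two lifts are equivalent if they are conjugate by an element reducing to $1$. All lifts factor through the extension of $G$ by the pro-$p$ completion of $N_0$, which is topologically finitely generated. So Mazur's theory applies (\cite{Mazur}; for $PGL_\ell$ see \cite{Tilouine}). Because $H^0$ vanishes, equivalence classes of lifts correspond to local $\CO$-algebra maps $R\to B$ from a universal ring $R$. Because $H^2$ vanishes, $R=\CO[[x_1,\dots,x_m]]$. We choose the coordinates so that $\rho_0$ corresponds to the quotient by $J=(x_1,\dots,x_m)$.

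Since $N_0$ is admissible, it contains a subgroup $N_1$ of finite index which is normal in $\pi$. Lift a basis of a central subgroup $\Z^2$ of finite index in $\pi/N_1$ to elements $t_1,t_2\in\pi$. Conjugation by $t_i$ fixes $\rho_0$, so it induces an $\CO$-automorphism $\theta_i$ of $R$ preserving $J$. The $\theta_i$ commute, because $[t_1,t_2]\in N_0$ and conjugation by an element of $N_0$ does not change equivalence classes of lifts.

Replace $t_1$ by a power so that the matrix $\Theta\in GL_m(\CO)$ of $\theta=\theta_1$ on $J/J^2$ is congruent to $1$ modulo $p$. As $p$ is odd, no eigenvalue of $\Theta$ is a root of unity other than $1$. So $1+\Theta+\dots+\Theta^{e-1}$ has nonzero determinant for every $e\geq1$.

\smallskip\emph{Step 3: A periodic point.}
Let $I_e\subset J$ be the ideal generated by the $m$ elements $\theta^e(x_i)-x_i$. It contains $\theta^e(h)-h$ for all $h\in R$, so it is preserved by $\theta_2$. We claim that, for some $e$, there is a minimal prime $P$ over $I_e$ which does not contain $J$.

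Otherwise every $I_e$ has radical $J$. Being generated by $m$ elements and of height $m$ in a regular ring, $I_e$ is unmixed and hence $J$-primary. So $I_e=R\cap I_eR_J$. Let $f$ be the column vector with entries $\theta(x_i)-x_i$. Taylor expansion gives $\theta(f)=Mf$ for a matrix $M\equiv\Theta\bmod J$. It follows that
$$\theta^e(x)-x=\sum_{j=0}^{e-1}\theta^j(f)=M_ef,\qquad M_e\equiv1+\Theta+\dots+\Theta^{e-1}\bmod J.$$
The matrix $M_e$ is invertible over $R_J$. Hence $I_e=I_1$ for all $e$. On the other hand, let $\m$ be the maximal ideal of $R$. Then $\theta$ has finite order on the finite ring $R/\m^j$, so $I_e\subset\m^j$ for a suitable $e$. Thus $I_1=0$, which contradicts $m>0$ and proves the claim.

\smallskip\emph{Step 4: Conclusion.}
Put $B=R/P$, and let $\rho:N\to PGL_\ell(B)$ be the corresponding lift. If $\rho(N_0)$ were trivial, then $\rho$ would factor through $G$. Since $p\nmid|G|$, it would be equivalent to $\rho_0$, and $P$ would contain $J$. So $\rho(N_0)\neq1$. In particular the local domain $B$ is not a field, and it is dominated by a discrete valuation ring with uniformizer $\varpi$.

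Let $\Sigma\subset\rho(N_0)$ be a nontrivial normal subgroup of $\rho(N)$. Take $i\geq1$ maximal such that all elements of $\Sigma$ have the form $1+\varpi^i\xi$. The reductions of these $\xi$ span a nonzero $G$-invariant subspace of $\g$ over the residue field. By (ii), two of them have nonzero bracket. The commutator of the corresponding elements of $\Sigma$ is then nontrivial modulo $\varpi^{2i+1}$. So $\Sigma^{(1)}\neq1$. By induction, $\rho(N_0)$ is not solvable.

Since $I_e\subset P$, there is $h\in PGL_\ell(B)$ with $\rho(t_1^e\gamma t_1^{-e})=h\rho(\gamma)h^{-1}$ for all $\gamma\in N$. So $\rho$ extends to $K=N\rtimes\langle t_1^e\rangle$. The automorphism $\theta_2$ permutes the finitely many minimal primes over $I_e$. Some power $\theta_2^{e'}$ therefore induces an automorphism of $B$, and $t_2^{e'}$ normalizes $N\cap\ker\rho$. The group $\pi'$ generated by $K$ and $t_2^{e'}$ has finite index in $\pi$, and $\pi'/K\cong\Z$. Embedding $PGL_\ell(B)$ into $GL_{\ell^2}$ of the fraction field of $B$, we obtain a contradiction to \ref{linear} for $\pi'$.
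\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be odd, with fundamental group $\pi$. If the signature is $-16$, then $\pi$ has no proper subgroup of finite index. So $H_1(X;\Z)=0$, and (1) and (3) fail. If $\pi$ is residually finite, it is trivial, and $X$ is homeomorphic to a $K3$-surface by Freedman's classification \cite{FQ}. So (2) fails too.

Now let the signature be zero. Then $\chi(X)=0$ and $b_1(X)=1+b_2^+(X)\geq2$, and $\pi$ is virtually prosolvable by \ref{two}. Choose a $\Z^2$-covering $Y\to X$ and put $N=\pi_1(Y)$.

(1) Consider the exact sequence $H_1(Y;\Z)\to H_1(X;\Z)\to\Z^2\to0$. By \ref{duality} and \ref{rank}, the first group embeds into $\Q^2$. Its image is finitely generated, and hence is generated by two elements. So $H_1(X;\Z)$ is generated by four elements. This means $b_1(X)+t(X)\leq4$, that is, $b_2^+(X)+t(X)\leq3$.

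(2) By \ref{rank} there is an admissible covering $Y'$ of $Y$ with maximal first Betti number. Passing to a further covering, we may assume that $Y'$ is a $\Z^2$-covering of a finite covering $X'$ of $X$ with prosolvable group $\pi'$. Put $N'=\pi_1(Y')$. For an admissible subgroup $L\subset N'$, the map $H_1(L;\Z)\to H_1(N';\Z)$ is rationally surjective. Both groups are torsion free of the same rank, so the map is injective. Thus $L^{(1)}=L\cap N'^{(1)}$.

We claim that $f(N')$ is abelian for every homomorphism $f$ from $\pi'$ onto a finite group. If not, then $f(N')$ is solvable and nonabelian. After dividing by $f(N')^{(2)}$ it is metabelian and still nonabelian. The subgroup $L=N'\cap f^{-1}(f(N')^{(1)})$ is admissible and contains $N'^{(1)}$. So $N'^{(1)}=L^{(1)}$, and this group is killed by $f$ because $f(L)$ is abelian. This contradiction proves the claim. In particular, all finite quotients of $\pi'$ are metabelian.

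Assume now that $\pi$ is residually finite. By the claim, $N'$ is abelian. So it is torsion free of rank $0$ or $2$. Rank $0$ would give $\pi'\cong\Z^2$, which is excluded by \ref{two}. By Hopf's theorem, $H_2(Y';\Z)\cong\Z$ maps onto $H_2(N';\Z)=\Lambda^2N'$. For independent elements $u,v\in N'$, the map $w\mapsto(w\wedge u,w\wedge v)$ embeds $N'$ into $\Lambda^2N'\oplus\Lambda^2N'$. Hence $N'$ is finitely generated, and $N'\cong\Z^2$.

The rest follows known lines, compare \cite{Eckmann}, \cite{FV2}. The group $\pi'$ is poly-$\Z$ of Hirsch length $4$. So $\Lambda=\Z\pi'$ is a noetherian domain, and $H^i(\pi';\Lambda)=0$ for $i\neq4$. Let $\tilde X$ be the universal covering. Poincar\'e duality gives $H_3(\tilde X)=H_4(\tilde X)=0$ and an embedding
$$H_2(\tilde X)\cong H^2(X';\Lambda)\hookrightarrow\Hom_\Lambda(H_2(\tilde X),\Lambda).$$
The rank of $H_2(\tilde X)$ over the skew field of fractions of $\Lambda$ is $\chi(X')=0$. So the right hand side vanishes, and $X$ is aspherical.

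Consequently $N$ is torsion free and virtually $\Z^2$. It is thus $\Z^2$ or the Klein bottle group. Since $H_2(N;\Z)=H_2(Y;\Z)\cong\Z$, it is $\Z^2$. So $\pi$ is an extension of $\Z^2$ by $\Z^2$. Every such extension is the fundamental group of a $T^2$-bundle over $T^2$, and $X$ is homotopy equivalent to this bundle. Homotopy equivalent closed aspherical $4$-manifolds with poly-$\Z$ fundamental group are homeomorphic (\cite{FQ}, section~11.5). So (2) fails.

(3) Suppose $b_1(X)\geq3$, and let $Y\to X$ now be a $\Z^3$-covering with $N=\pi_1(Y)$. By \ref{duality}, $Y$ has the integral homology of a circle, with trivial action of the deck group. So $\pi/N^{(1)}$ is a central extension of $\Z^3$ by $\Z$. It is the fundamental group of a principal circle bundle $M$ over $T^3$. The classifying map $X\to M$ induces a homology isomorphism between the $\Z^3$-coverings. By the Cartan--Leray spectral sequence, it is itself an isomorphism in integral homology. So the cohomology rings of $X$ and $M$ agree, and (3) fails.
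\end{proof}

\end{document}
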